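\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=red]{hyperref}

\numberwithin{equation}{section}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{letterprop}[letterthm]{Proposition}
\newtheorem{letterapp}{Application}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{claim}[thm]{Claim}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\cA}{\mathfrak{A}}
\newcommand{\cC}{\mathfrak{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Cab}{\mathcal{C}_{\mathrm{ab}}}
\newcommand{\fp}{\mathfrak{p}}
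\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\rT}{\mathrm{T}}
\newcommand{\hE}{\widehat{\mathrm{E}}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}

\begin{document}

\title[Unique prime factorization without fullness]{Unique prime factorization without fullness\\ and type ${\rm III_0}$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a unique prime factorization theorem that applies to type ${\rm III_0}$ factors with any flow of weights. Let $M_1, \dots, M_n$ be nonamenable factors, each satisfying an Akemann--Ostrand condition relative to an abelian subalgebra. We show that, up to stable isomorphism, every tensor product decomposition of $M_1 \mathbin{\overline{\otimes}} \cdots \mathbin{\overline{\otimes}} M_n$ is obtained by grouping the $M_i$. The theorem covers all free ergodic nonamenable nonsingular actions of hyperbolic groups, strongly ergodic or not, as well as the factors arising from Bogoljubov actions of abelian groups on free Araki--Woods factors. For type ${\rm III_0}$ factors, uniqueness up to isomorphism cannot be improved to uniqueness up to unitary conjugacy.
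\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

A factor that is not of type ${\rm I}$ is {\em prime} if it is not the tensor product of two diffuse factors. The {\em unique prime factorization} problem asks when a tensor product of prime factors remembers them. The first positive answer was given by Ozawa--Popa \cite{OP03}, for von Neumann algebras of icc hyperbolic groups. Many other families of type ${\rm II_1}$ factors followed, among them free products \cite{Pe06} and factors arising from suitable strongly ergodic equivalence relations, group actions and groupoids \cite{Ho15, Dr19, FH25}. In type ${\rm III}$, Isono \cite{Is14} treated free quantum group factors and Houdayer--Isono \cite{HI15} treated a class of solid factors that contains all free Araki--Woods factors. A general theory of tensor product decompositions of full factors was then developed by Isono--Marrakchi \cite{IM19}.

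In each of these theorems, the prime factors are full. A type ${\rm III_0}$ factor is never full \cite{Co74} and never has a state with large centralizer, which is the other tool used in \cite{HI15}. Prime type ${\rm III_0}$ factors do exist. Houdayer--Vaes \cite{HV12} obtained examples from nonsingular actions of free groups, and Houdayer--Trom \cite{HT18} obtained examples from Bogoljubov actions on free Araki--Woods factors. To our knowledge, unique prime factorization has remained open for all of them.

In this paper, we solve the problem for a class of factors that contains both families. We make no fullness assumption on the given factors and no assumption on the unknown ones. Throughout, von Neumann algebras have separable predual, with the exception of biduals of ${\rm C^*}$-algebras. We write $P \approx Q$ when $P$ and $Q$ are {\em stably isomorphic}, that is, $P \ovt \B(\ell^2) \cong Q \ovt \B(\ell^2)$. For type ${\rm III}$ factors, this is the same as $P \cong Q$.

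\subsection*{Unique prime factorization}

Let $N \subset M$ be any unital inclusion with a faithful normal conditional expectation. Represent $M$ in standard form on $\rL^2(M)$, with conjugation $J$, and denote by $e_N$ the Jones projection. Put
$$\cK(M, N) = \overline{\operatorname{span}}^{\|\cdot\|} \left\{ x \, JyJ \, e_N \, T \mid x, y \in M, \; T \in \B(\rL^2(M)) \right\}.$$
For $N = \C 1$, this is the algebra of compact operators.

\begin{definition}
The class $\Cab$ consists of the nonamenable factors $M$ for which there exist an abelian subalgebra with expectation $A \subset M$ and unital ${\rm C^*}$-algebras $\cA \subset \cC \subset \B(\rL^2(M))$ such that
\begin{itemize}
\item $\cA$ is a $\sigma$-weakly dense subalgebra of $M$,
\item $\cC$ is nuclear, and
\item $[c, JbJ] \in \cK(M, A)$ for all $c \in \cC$ and all $b \in \cA$.
\end{itemize}
\end{definition}

When $A = \C 1$, this is the strong condition (AO) of \cite{HI15}. Relative conditions of this kind go back to Ozawa \cite{Oz04} and are studied systematically by Ding--Peterson \cite{DP23}.

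Given factors $M_1, \dots, M_n$ and a subset $S \subset \{1, \dots, n\}$, we denote by $M_S$ the tensor product of the $M_i$ for $i \in S$, with $M_\emptyset = \C$. Our main result reads as follows.

\begin{letterthm}\label{thm-upf}
Let $M_1, \dots, M_n$ be any factors in the class $\Cab$. Let $Q_1, \dots, Q_m$ be any factors such that
$$M_1 \ovt \cdots \ovt M_n \approx Q_1 \ovt \cdots \ovt Q_m.$$
Then there exists a partition $\{1, \dots, n\} = S_1 \sqcup \cdots \sqcup S_m$ into possibly empty subsets such that $Q_j \approx M_{S_j}$ for every $1 \leq j \leq m$. In particular, the following assertions hold.
\begin{itemize}
\item [$(\rm i)$] Every factor in the class $\Cab$ is prime.
\item [$(\rm ii)$] If all the $Q_j$ are prime, then $m = n$ and, after reordering, $Q_i \approx M_i$ for every $1 \leq i \leq n$.
\end{itemize}
\end{letterthm}

The next theorem supplies the examples. Recall that all hyperbolic groups are bi-exact \cite[Chapter 15]{BO08}.

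\begin{letterthm}\label{thm-examples}
A nonamenable factor $M$ belongs to the class $\Cab$ in each of the following cases.
\begin{itemize}
\item [$(\rm i)$] $M = \rL^\infty(X) \rtimes \Gamma$, where $\Gamma$ is any countable bi-exact group and $\Gamma \curvearrowright (X, \mu)$ is any nonsingular action.
\item [$(\rm ii)$] $M = \Gamma(H_\R, U)'' \rtimes G$, where $G$ is any countable abelian group acting on a free Araki--Woods factor by Bogoljubov automorphisms.
\item [$(\rm iii)$] $M$ satisfies the strong condition {\rm (AO)} of \cite{HI15}.
\end{itemize}
\end{letterthm}

We say that a factor $Q$ {\em divides} a factor $M$ if $M \approx Q \ovt D$ for some factor $D$. Theorem \ref{thm-upf} is deduced by a counting argument from the following statement, which allows us to delete one of the $M_i$.

\begin{letterthm}\label{thm-division}
Let $M_0$ be any amenable factor and $M_1, \dots, M_n$ any factors in the class $\Cab$. Let $Q$ and $P$ be any factors such that $P$ is nonamenable and
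$$M_0 \ovt M_1 \ovt \cdots \ovt M_n \approx Q \ovt P.$$
Then there exists $1 \leq i \leq n$ such that $Q$ divides $M_0 \ovt M_{\{1, \dots, n\} \setminus \{i\}}$.
\end{letterthm}

The proof of Theorem \ref{thm-division} has two steps. Write $L$ for the tensor product in which $M_i$ is omitted, and $A_i \subset M_i$ for the abelian subalgebra. The first step intertwines $Q$ into $L \ovt A_i$, in the sense of Popa \cite{Po03}, for some $i$. It follows Ozawa's proof of solidity \cite{Oz03, OP03}. For subalgebras of type ${\rm III}$, relative solidity theorems of this kind are due to Isono \cite{Is25}, who builds on Marrakchi's weak relative Dixmier property \cite{Ma19}. Since our $Q$ is a tensor factor, a short direct argument is available, and we give it in Section \ref{section-averaging}.

The second step replaces fullness. It is not possible in general to intertwine $Q$ further into $L$. We show instead that $Q$ splits off a corner of an amplification of the relative bicommutant of $L \ovt A_i$. This bicommutant has the form $L \ovt Z$ with $Z$ abelian, and its central decomposition shows that $Q$ divides $L$.

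\subsection*{Tensor products of type ${\rm III_0}$ factors}

Combining Theorem \ref{thm-upf} with the uniqueness of Cartan subalgebras from \cite{HV12}, we classify tensor products of group measure space factors. We call an action nonamenable when its crossed product is nonamenable.

\begin{letterapp}\label{app-actions}
Let $\Gamma_i \curvearrowright X_i$, for $1 \leq i \leq n$, and $\Lambda_j \curvearrowright Y_j$, for $1 \leq j \leq m$, be any free ergodic nonamenable nonsingular type ${\rm III}$ actions of hyperbolic groups. The following assertions are equivalent.
\begin{itemize}
\item [$(\rm i)$] $\overline{\bigotimes}_{i = 1}^n (\rL^\infty(X_i) \rtimes \Gamma_i) \cong \overline{\bigotimes}_{j = 1}^m (\rL^\infty(Y_j) \rtimes \Lambda_j)$.
\item [$(\rm ii)$] $m = n$ and, after reordering, $\Gamma_i \curvearrowright X_i$ and $\Lambda_i \curvearrowright Y_i$ are orbit equivalent for every $i$.
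\end{itemize}
\end{letterapp}

Theorem \ref{thm-upf} also turns the modular invariants of each prime factor into invariants of the tensor product. By comparison, Connes' invariant $\rT$ of a tensor product only records the intersection of the invariants of the factors.

\begin{letterapp}\label{app-flows}
The following assertions hold.
\begin{itemize}
\item [$(\rm i)$] To every conjugacy class $F$ of properly ergodic flows, one can associate a prime type ${\rm III_0}$ factor $M(F)$ with flow of weights $F$, in such a way that the isomorphism class of $M(F_1) \ovt \cdots \ovt M(F_n)$ determines the list $(F_1, \dots, F_n)$ up to permutation.
\item [$(\rm ii)$] Let $U : \R \curvearrowright H_\R$ be any nonzero mixing strongly continuous orthogonal representation. For every countable dense subgroup $G < \R$, put $N(G) = \Gamma(H_\R, U)'' \rtimes G$, where $G$ acts through $U|_G$. The isomorphism class of the tensor product of type ${\rm III_0}$ factors $N(G_1) \ovt \cdots \ovt N(G_n)$ determines the list $(G_1, \dots, G_n)$ up to permutation.
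\end{itemize}
\end{letterapp}

\subsection*{Unitary conjugacy}

The factorizations in \cite{OP03, HI15} are unique up to stable unitary conjugacy. Hoff \cite{Ho15} observed that property Gamma prevents this for type ${\rm II_1}$ factors. The obstruction is present in all types, and in particular for any two type ${\rm III_0}$ factors. This is why Theorem \ref{thm-upf} is stated in terms of isomorphisms.

\begin{letterprop}\label{prop-sharp}
Let $M_1$ and $M_2$ be any factors that are not full. Then there exists an approximately inner automorphism $\alpha$ of $M_1 \ovt M_2$ such that $\alpha(M_1)$ is not unitarily conjugate to $M_1$.
\end{letterprop}

{\hypersetup{linkcolor=black}
\tableofcontents }

\section{Preliminaries}

\subsection{The basic construction}

Let $N \subset M$ be any unital inclusion with a faithful normal conditional expectation. The basic construction $\langle M, N \rangle = (JNJ)'$ is generated by $M$ and $e_N$. The projection $e_N$ commutes with $N$ and has central support $1$, and the map $a \mapsto a e_N$ is an isomorphism from $N$ onto $e_N \langle M, N \rangle e_N$. By \cite{Ko85}, there exists a faithful normal semifinite operator valued weight $\hE_N$ from $\langle M, N \rangle$ to $M$ such that
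$$\forall x \in M, \quad \hE_N(x^* e_N x) = x^*x.$$
In particular, $e_N x = 0$ forces $x = 0$. We put
$$\fp_N = \left\{ y \in \langle M, N \rangle_+ \mid \hE_N(y) \text{ is bounded} \right\}.$$
This is a hereditary cone. We will use the push down lemma \cite[Proposition 2.2]{ILP96}, which requires no factoriality assumption (see \cite[Section 2]{HI15}).

\begin{lem}\label{lem-push}
Let $V \in e_N \langle M, N \rangle$ be any element such that $V^*V \in \fp_N$. Then $V = e_N w$ for some $w \in M$.
\end{lem}

Recall also that every normal weight is a supremum of normal positive functionals, and hence is $\sigma$-weakly lower semicontinuous \cite[Theorem VII.1.11]{Ta03}.

\subsection{Stable isomorphism and central decomposition}

A corner of a von Neumann algebra is stably isomorphic to the direct summand given by its central support. This leads to the following criterion for divisibility.

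\begin{lem}\label{lem-fibers}
Let $L$ and $Q$ be any factors and $Z$ any abelian von Neumann algebra. Assume that a nonzero corner of $\B(\ell^2) \ovt L \ovt Z$ is isomorphic to $Q \ovt D$ for some von Neumann algebra $D$. Then $Q$ divides $L$.
\end{lem}

\begin{proof}
There exists a nonzero projection $z_0 \in Z$ such that
$$\B(\ell^2) \ovt L \ovt Zz_0 \cong \B(\ell^2) \ovt Q \ovt D.$$
Let $D = \int^\oplus D_t \, {\rm d}\nu(t)$ be the central decomposition of $D$. The central decomposition of the left hand side has constant fiber $\B(\ell^2) \ovt L$, and that of the right hand side has fibers $\B(\ell^2) \ovt Q \ovt D_t$. By uniqueness of the central decomposition \cite[Section IV.8]{Ta02}, we have $L \approx Q \ovt D_t$ for almost every $t$.
\end{proof}

\subsection{A criterion for amenability}

The next lemma is a variant of the last step in the proof of solidity in \cite{Oz03}. We abbreviate unital completely positive to ucp.

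\begin{lem}\label{lem-amenable}
Let $P \subset M$ be any unital inclusion and $\Phi : M \to P$ any normal ucp map that is the identity on $P$. Let $\cA \subset \cC$ be any unital inclusion of ${\rm C^*}$-algebras, where $\cA$ is a $\sigma$-weakly dense subalgebra of $M$ and $\cC$ is nuclear. If $\Phi|_{\cA}$ extends to a ucp map $\cC \to P$, then $P$ is amenable.
\end{lem}

\begin{proof}
Denote by $\widetilde \Phi : \cC^{**} \to P$ the normal extension of the given map $\cC \to P$, and by $\pi : \cA^{**} \to M$ the normal extension of the inclusion $\cA \subset M$. On $\cA^{**} \subset \cC^{**}$, we have $\widetilde \Phi = \Phi \circ \pi$, since both maps are normal and agree on $\cA$. As $\pi$ is normal and onto, there exists a possibly nonunital $\ast$-homomorphism $j : M \to \cA^{**}$ such that $\pi \circ j = \id_M$. Then $\widetilde \Phi \circ j|_P = \id_P$. Since $\cC$ is nuclear, $\cC^{**}$ is injective \cite[Chapter 9]{BO08}. The identity map of $P$ thus factors through an injective algebra by completely positive contractions, and so $P$ is injective.
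\end{proof}

\section{Averaging over a tensor factor}\label{section-averaging}

We fix the following notation. Let $Q$ and $P$ be any factors, where $Q$ is either finite or of type ${\rm III}$. Put $M = Q \ovt P$. Choose a faithful normal state $\varphi = \varphi_Q \otimes \varphi_P$ on $M$, taking for $\varphi_Q$ the trace when $Q$ is finite.

Call a map on $\B(\rL^2(M))$ {\em elementary} if it has the form
$$T \mapsto \sum_{k = 1}^r a_k^* T a_k, \quad \text{where } a_1, \dots, a_r \in Q \text{ and } \sum_{k = 1}^r a_k^* a_k = 1.$$
Denote by $\cS_0$ the closure of the set of elementary maps for pointwise $\sigma$-weak convergence. This is a compact convex set of ucp maps. It is stable under composition, because $\Phi \circ \Psi$ is continuous in $\Phi$, and is continuous in $\Psi$ when $\Phi$ is elementary. Every $\Psi \in \cS_0$ is bimodular over the commutant of $Q$, hence over $P$ and over $JMJ$. It also maps any von Neumann algebra containing $Q$ into itself. Put
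$$\cS = \left\{ \Psi \in \cS_0 \mid \varphi(\Psi(x)) = \varphi(x), \; \forall x \in M \right\}.$$
Then $\cS$ is a compact convex semigroup containing the identity. Since $\varphi$ is faithful and normal, the restriction $\Psi|_M$ is normal for every $\Psi \in \cS$.

\begin{lem}\label{lem-states}
Assume that $Q$ is of type ${\rm III}$. For every normal state $\omega$ on $Q$, there exists $\Psi_\omega \in \cS_0$ such that $\Psi_\omega(x) = 1 \otimes (\omega \otimes \id_P)(x)$ for every $x \in M$.
\end{lem}

\begin{proof}
Denote by $\Sigma$ the set of all states $\omega$ on $Q$, normal or not, for which some $\Psi \in \cS_0$ satisfies $\Psi(a) = \omega(a) 1$ for every $a \in Q$. This set is convex and weak$^*$ compact. By Dixmier's approximation theorem, any finite subset of $Q$ can be moved arbitrarily close to the scalars by a single convex combination of inner automorphisms. Taking a cluster point, we obtain an element $\omega_0 \in \Sigma$.

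We have $\omega_0(v^* \, \cdot \, v) \in \Sigma$ for every isometry $v \in Q$. Every nonzero projection of $Q$ is the range projection of an isometry. Applying this to spectral projections, we get
$$\forall a = a^* \in Q, \quad \sup_{\omega \in \Sigma} \omega(a) = \max \operatorname{sp}(a).$$
By the Hahn--Banach theorem, $\Sigma$ contains every state on $Q$.

Let now $\omega$ be a normal state and $\Psi_\omega \in \cS_0$ a corresponding map. For all $\chi_1 \in Q_\ast$, $\chi_2 \in P_\ast$ and $x \in M$, the identity
$$(\chi_1 \otimes \chi_2)(\Psi(x)) = \chi_1 \left( \Psi((\id_Q \otimes \chi_2)(x)) \right)$$
holds for elementary maps $\Psi$, and hence for all $\Psi \in \cS_0$. For $\Psi = \Psi_\omega$, the right hand side equals $\chi_1(1) \, (\omega \otimes \chi_2)(x)$. This proves the lemma.
\end{proof}

\begin{lem}\label{lem-fixed}
Let $y \in \B(\rL^2(M))$ be any self-adjoint element such that $\Psi(y) = y$ and $\Psi(y^2) = y^2$ for every $\Psi \in \cS$. Then $y$ commutes with $Q$.
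\end{lem}

\begin{proof}
If $Q$ is finite, then $\Ad(u) \in \cS$ for every $u \in \mathcal U(Q)$ and we are done.

Assume that $Q$ is of type ${\rm III}$. Let $q \in Q$ be any contraction such that $\varphi_Q(q^* \, \cdot \, q) \leq \frac12 \varphi_Q$. Every element that is entire analytic for $\sigma^{\varphi_Q}$ is a scalar multiple of such a contraction, so it suffices to show that $yq = qy$. Put
$$t = \varphi_Q(q^*q), \quad \omega = \frac{\varphi_Q - \varphi_Q(q^* \, \cdot \, q)}{1 - t} \quad \text{and} \quad b = (1 - q^*q)^{1/2}.$$
Then $\omega$ is a normal state on $Q$. With $\Psi_\omega$ as in Lemma \ref{lem-states}, define the completely positive maps $\Theta_1(T) = q^* T q$ and $\Theta_2(T) = b \Psi_\omega(T) b$. Their sum $\Theta$ lies in $\cS_0$. Since $\varphi_Q(b^2) = 1 - t$, we have
$$\varphi \circ \Theta|_M = \varphi_Q(q^* \, \cdot \, q) \otimes \varphi_P + (1 - t) \, \omega \otimes \varphi_P = \varphi$$
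and so $\Theta \in \cS$. For $k \in \{1, 2\}$, put
$$d_k = \Theta_k(y^2) - \Theta_k(y) y - y \Theta_k(y) + y \Theta_k(1) y.$$
By $2$-positivity of $\Theta_k$, we have $d_k \geq 0$. Since $\Theta$ fixes $1$, $y$ and $y^2$, we have $d_1 + d_2 = 0$. Therefore $(yq - qy)^*(yq - qy) = d_1 = 0$.
\end{proof}

We can now run the minimal norm argument from Popa's intertwining theorem \cite{Po03}, with the semigroup $\cS$ in place of the unitary group.

\begin{prop}\label{prop-averaging}
Let $N_1, \dots, N_n \subset M$ be any unital von Neumann subalgebras with expectation. Assume that $Q' \cap \fp_{N_i} = \{0\}$ for every $1 \leq i \leq n$. Then there exists $\Psi \in \cS$ that vanishes on $\cK(M, N_i)$ for every $1 \leq i \leq n$.
\end{prop}

\begin{proof}
Let $N$ be one of the $N_i$ and consider the faithful normal weight $\widehat \varphi = \varphi \circ \hE_N$ on $\langle M, N \rangle$. It is finite on $\fp_N$.

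\begin{claim}\label{claim-weight}
For all $y \in \fp_N$ and all $\Psi \in \cS$, we have $\Psi(y) \in \fp_N$ and $\widehat \varphi(\Psi(y)) \leq \widehat \varphi(y)$.
\end{claim}

Indeed, write $\Psi$ as the limit of a net of elementary maps $\Psi_\lambda$. Since $\hE_N$ is $M$-bimodular, we have $\hE_N(\Psi_\lambda(y)) = \Psi_\lambda(\hE_N(y))$. For every positive $\chi \in M_\ast$, lower semicontinuity of the normal weight $\chi \circ \hE_N$ gives
$$\chi(\hE_N(\Psi(y))) \leq \liminf_\lambda \chi(\Psi_\lambda(\hE_N(y))) = \chi(\Psi(\hE_N(y))).$$
Thus $\hE_N(\Psi(y)) \leq \Psi(\hE_N(y))$, and the claim follows by applying $\varphi$.

\begin{claim}\label{claim-zero}
For every $y_0 \in \fp_N$, there exists $\Psi \in \cS$ such that $\Psi(y_0) = 0$.
\end{claim}

Indeed, the set $\mathcal Y = \{\Psi(y_0) \mid \Psi \in \cS\}$ is convex, $\sigma$-weakly compact, stable under $\cS$ and contained in $\fp_N$. For $y \in \mathcal Y$, we have $y^2 \leq \|y\| y$ and so $y^2 \in \fp_N$. The function $y \mapsto \widehat \varphi(y^2)$ is therefore finite on $\mathcal Y$. It is $\sigma$-weakly lower semicontinuous, being a supremum of functions $y \mapsto \chi(y^*y)$ with $\chi$ normal and positive. It is strictly convex by the parallelogram identity. Hence it has a unique minimizer $y \in \mathcal Y$.

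For every $\Psi \in \cS$, Kadison's inequality and Claim \ref{claim-weight} give
$$\widehat \varphi(\Psi(y)^2) \leq \widehat \varphi(\Psi(y^2)) \leq \widehat \varphi(y^2).$$
By uniqueness of the minimizer, $\Psi(y) = y$. Then $\Psi(y^2) - y^2$ is positive and has weight zero, so that $\Psi(y^2) = y^2$. Lemma \ref{lem-fixed} shows that $y \in Q' \cap \fp_N = \{0\}$. This proves the claim.

Let $F \subset M$ be any finite subset and put $y_i = \sum_{x \in F} x e_{N_i} x^* \in \fp_{N_i}$. By Claims \ref{claim-weight} and \ref{claim-zero}, we may successively choose $\Psi_1, \dots, \Psi_n \in \cS$ such that $\Psi_i$ vanishes at $(\Psi_{i - 1} \circ \cdots \circ \Psi_1)(y_i)$. The map $\Psi_n \circ \cdots \circ \Psi_1$ vanishes at every $y_i$, and by positivity at each of its summands. Since $\cS$ is compact, there exists $\Psi \in \cS$ such that $\Psi(x e_{N_i} x^*) = 0$ for all $x \in M$ and all $i$.

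For every $T \in \B(\rL^2(M))$, we then have
$$\Psi(x e_{N_i} T) \Psi(x e_{N_i} T)^* \leq \|T\|^2 \, \Psi(x e_{N_i} x^*) = 0.$$
As $\Psi$ is $JMJ$-bimodular, it vanishes on $\cK(M, N_i)$.
\end{proof}

\section{Splitting inside the relative bicommutant}

The next proposition deals with the case left aside in Proposition \ref{prop-averaging}. The construction of the intertwiner at the start of its proof is taken from \cite[Section 4]{HI15}. The remainder extends the splitting argument of \cite{OP03}, where $N$ is itself a tensor factor, to an arbitrary subalgebra $N$.

\begin{prop}\label{prop-splitting}
Let $Q$ and $P$ be any factors and put $M = Q \ovt P$. Let $N \subset M$ be any unital von Neumann subalgebra with expectation such that $Q' \cap \fp_N \neq \{0\}$. Put $C = N' \cap M$ and $\widetilde N = C' \cap M$.

Then a nonzero corner of $\B(\ell^2) \ovt \widetilde N$ is isomorphic to $Q \ovt D$ for some von Neumann algebra $D$.
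\end{prop}

\begin{proof}
Passing to a spectral projection, we find a nonzero projection $r \in Q' \cap \fp_N$. Since $e_N$ has central support $1$, there exists a sequence of partial isometries $V_k \in e_N \langle M, N \rangle$ such that $\sum_k V_k^* V_k = r$. Define $\theta_{kl}(a) \in N$ by
$$\forall a \in Q, \quad V_k \, a \, V_l^* = \theta_{kl}(a) e_N.$$
As $r$ commutes with $Q$, the map $\theta = [\theta_{kl}] : Q \to \B(\ell^2) \ovt N$ is a normal $\ast$-homomorphism, possibly nonunital, and $V_k a = \sum_l \theta_{kl}(a) V_l$.

By Lemma \ref{lem-push}, we have $V_k = e_N w_k$ with $w_k \in M$. Since $\sum_k w_k^* w_k = \hE_N(r)$, the column $w = (w_k)_k$ is bounded and nonzero. The relation $e_N w_k a = e_N \sum_l \theta_{kl}(a) w_l$ implies that $wa = \theta(a) w$. The partial isometry $v$ in the polar decomposition of $w$ is thus a nonzero column with entries in $M$ such that
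$$\forall a \in Q, \quad va = \theta(a) v.$$

Put $\mathcal M = \B(\ell^2) \ovt M$, $f = \theta(1)$ and $\cD = \theta(Q)' \cap f \mathcal M f$. Then $vv^* \in \cD$. Denote by $z$ the central support of $vv^*$ in $\cD$. For every $c \in C$, the element $1 \otimes c$ commutes with $\B(\ell^2) \ovt N$, and so $(1 \otimes c) f \in \cD$. It follows that $z$ commutes with $1 \otimes C$, that is,
\begin{equation}\label{eq-support}
z \in \B(\ell^2) \ovt \widetilde N.
\end{equation}

Choose a sequence of partial isometries $d_j \in \cD$ such that $d_j^* d_j \leq vv^*$ and $\sum_j d_j d_j^* = z$. Let $R \in \mathcal M$ be the matrix whose $j$th column is $d_j v$. We have $RR^* = z$ and $R (1 \otimes a) = \theta(a) R$ for every $a \in Q$. The projection $s = R^*R$ commutes with $1 \otimes Q$ and hence lies in $\B(\ell^2) \ovt P$. Putting $P_0 = s(\B(\ell^2) \ovt P)s$, we obtain an isomorphism
$$\rho : z \mathcal M z \to s \mathcal M s = Q \ovt P_0 : x \mapsto R^* x R$$
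such that $\rho(\theta(a) z) = a \otimes 1$ for every $a \in Q$.

The algebra $(1 \otimes C) z$ commutes with $\theta(Q) z$. Since $Q$ is a factor, its image under $\rho$ is $1 \otimes C_0$ for some von Neumann subalgebra $C_0 \subset P_0$. By \eqref{eq-support}, the relative commutant of $(1 \otimes C) z$ in $z \mathcal M z$ equals $z (\B(\ell^2) \ovt \widetilde N) z$. Therefore
$$\rho \left( z (\B(\ell^2) \ovt \widetilde N) z \right) = (1 \otimes C_0)' \cap (Q \ovt P_0) = Q \ovt (C_0' \cap P_0).$$
This finishes the proof, with $D = C_0' \cap P_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-division}]
Replacing $Q$ by a corner, we may assume that $Q$ is finite or of type ${\rm III}$. Replacing then $M_0$ and $P$ by their tensor products with $\B(\ell^2)$, we may assume that
$$M = M_0 \ovt M_1 \ovt \cdots \ovt M_n = Q \ovt P.$$
We use the notation of Section \ref{section-averaging}. The standard form of $M$ is the tensor product of those of the $M_i$, and $J = J_0 \otimes \cdots \otimes J_n$.

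For $1 \leq i \leq n$, let $A_i$, $\cA_i$ and $\cC_i$ witness that $M_i \in \Cab$. By \cite{Co75}, the amenable factor $M_0$ is approximately finite dimensional, so it has a $\sigma$-weakly dense unital nuclear ${\rm C^*}$-subalgebra $\cA_0 = \cC_0$. Put
$$\cA = \cA_0 \otimes_{\min} \cdots \otimes_{\min} \cA_n \quad \text{and} \quad \cC = \cC_0 \otimes_{\min} \cdots \otimes_{\min} \cC_n.$$
Then $\cA$ is $\sigma$-weakly dense in $M$ and $\cC$ is nuclear. For $1 \leq i \leq n$, put $L_i = M_0 \ovt M_{\{1, \dots, n\} \setminus \{i\}}$ and $N_i = L_i \ovt A_i \subset M$. The Jones projection of $N_i$ is $e_{A_i}$, placed in the $i$th position.

\begin{claim}\label{claim-location}
There exists $1 \leq i \leq n$ such that $Q' \cap \fp_{N_i} \neq \{0\}$.
\end{claim}

Indeed, assume otherwise and let $\Psi \in \cS$ be given by Proposition \ref{prop-averaging}. For $c_i \in \cC_i$ and $b_i \in J_i \cA_i J_i$, we have
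$$\left[ \bigotimes_{i = 0}^n c_i \, , \, \bigotimes_{i = 0}^n b_i \right] = \sum_{i = 0}^n \left( \bigotimes_{j < i} b_j c_j \right) \otimes [c_i, b_i] \otimes \left( \bigotimes_{j > i} c_j b_j \right).$$
The term of index $0$ is zero. The term of index $i \geq 1$ lies in $\cK(M, N_i)$, because $\cK(M, N_i)$ is a right ideal of $\B(\rL^2(M))$ that contains the copy of $\cK(M_i, A_i)$ in the $i$th position. By linearity and continuity, we obtain
$$\forall c \in \cC, \forall b \in \cA, \quad [\Psi(c), JbJ] = \Psi([c, JbJ]) = 0.$$
Hence $\Psi(\cC) \subset (J \cA J)' = M$. Put $\rE = \varphi_Q \otimes \id_P : M \to P$. The ucp map $\rE \circ \Psi|_M$ is normal and is the identity on $P$. Its restriction to $\cA$ extends to the ucp map $\rE \circ \Psi|_{\cC}$. Lemma \ref{lem-amenable} shows that $P$ is amenable. This contradiction proves the claim.

Fix $i$ as in Claim \ref{claim-location} and put $Z = (A_i' \cap M_i)' \cap M_i$. Since $A_i$ is abelian, it is contained in $A_i' \cap M_i$, and so $Z \subset A_i' \cap M_i$. Thus $Z$ is the center of $A_i' \cap M_i$, and in particular it is abelian. Since $L_i$ is a factor, we have
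$$N_i' \cap M = 1 \otimes (A_i' \cap M_i) \quad \text{and} \quad (N_i' \cap M)' \cap M = L_i \ovt Z.$$
Proposition \ref{prop-splitting} and Lemma \ref{lem-fibers} now imply that $Q$ divides $L_i$.
\end{proof}

\section{Unique prime factorization}

\begin{proof}[Proof of Theorem \ref{thm-upf}]
Observe that $M_S$ is nonamenable unless $S = \emptyset$. Items $(\rm i)$ and $(\rm ii)$ thus follow from the existence of the partition, which we prove by induction on $n \geq 0$, for all families in $\Cab$ at once. When $n = 0$, all the $Q_j$ are of type ${\rm I}$ and there is nothing to prove. Let $n \geq 1$ and assume that the statement holds for fewer than $n$ factors. Put $M = M_1 \ovt \cdots \ovt M_n$.

\begin{claim}\label{claim-divisors}
If a factor $Q$ divides $M$, then $Q \approx M_S$ for some $S \subset \{1, \dots, n\}$.
\end{claim}

Indeed, write $M \approx Q \ovt P$. If $P$ is nonamenable, Theorem \ref{thm-division} with $M_0 = \C$ shows that $Q$ divides the tensor product of $n - 1$ of the $M_i$, and we apply the induction hypothesis. If $P$ is amenable, then $Q$ is not, and the same argument gives $P \approx M_T$ for some $T$. Amenability forces $T = \emptyset$, and so $Q \approx M$.

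By Claim \ref{claim-divisors}, we have $Q_j \approx M_{T_j}$ for some subsets $T_j$, which are not yet known to be disjoint. Concatenate the lists $(M_i)_{i \in T_j}$, for $1 \leq j \leq m$, into one list $(N_1, \dots, N_k)$. Then $k \geq 1$, every $N_l$ belongs to $\Cab$, and
\begin{equation}\label{eq-lists}
M_1 \ovt \cdots \ovt M_n \approx N_1 \ovt \cdots \ovt N_k.
\end{equation}
It suffices to find a bijection $\sigma : \{1, \dots, k\} \to \{1, \dots, n\}$ such that $N_l \approx M_{\sigma(l)}$ for every $l$. We can then take for $S_j$ the image under $\sigma$ of the $j$th block of indices.

\begin{claim}\label{claim-sublist}
For every $1 \leq l \leq k$, there exist $1 \leq i \leq n$ and an injective map $\iota : \{1, \dots, k\} \setminus \{l\} \to \{1, \dots, n\} \setminus \{i\}$ such that $N_h \approx M_{\iota(h)}$ for every $h \neq l$.
\end{claim}

Indeed, apply Theorem \ref{thm-division} to \eqref{eq-lists} with $P = N_l$. We obtain an index $i$ and a factor $D$ such that
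$$M_{\{1, \dots, n\} \setminus \{i\}} \approx N_{\{1, \dots, k\} \setminus \{l\}} \ovt D.$$
The induction hypothesis provides pairwise disjoint subsets $I_h \subset \{1, \dots, n\} \setminus \{i\}$, for $h \neq l$, such that $N_h \approx M_{I_h}$. They are nonempty since $N_h$ is nonamenable. If some $I_h$ had at least two elements, we would have $n > 1$, and the relation $N_h \approx M_{I_h}$ would contradict the induction hypothesis for the single factor $N_h$. Every $I_h$ is therefore a singleton, and the claim follows.

In particular, we have $k \leq n$. If $k < n$, the induction hypothesis for $N_1, \dots, N_k$, applied to \eqref{eq-lists}, yields a partition of $\{1, \dots, k\}$ into $n$ nonempty subsets, which is absurd. Thus $k = n$. The two lists now play symmetric roles, and Claim \ref{claim-sublist} also holds when they are exchanged.

If $n = 1$, we are done by \eqref{eq-lists}. Let $n \geq 2$ and assume that there is no bijection $\sigma$ as above. The two lists have the same length. Hence some stable isomorphism class $\mathfrak a$ occurs more often among the $N_l$ than among the $M_i$, and some other class $\mathfrak b$ occurs more often among the $M_i$ than among the $N_l$. If one of the $N_l$ were outside $\mathfrak a$, Claim \ref{claim-sublist} for this index $l$ would contradict the choice of $\mathfrak a$. So all the $N_l$ lie in $\mathfrak a$. By symmetry, all the $M_i$ lie in $\mathfrak b$. Since $n \geq 2$, Claim \ref{claim-sublist} shows that some $N_h$ is stably isomorphic to some $M_i$. Then $\mathfrak a = \mathfrak b$, a contradiction.
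\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-sharp}]
Put $M = M_1 \ovt M_2$. For $i \in \{1, 2\}$, choose a faithful normal state $\varphi_i$ on $M_i$, with vector $\xi_i \in \rL^2(M_i)$, and put $\xi = \xi_1 \otimes \xi_2$. The asymptotic centralizer of a factor that is not full is diffuse \cite[Section 3]{Co74}. We may thus choose centralizing sequences of projections $p_k \in M_1$ and $q_k \in M_2$ such that $\varphi_1(p_k) \to \frac12$ and $\varphi_2(q_k) \to \frac12$. The self-adjoint unitaries $w_k = 1 - 2 p_k \otimes q_k$ satisfy $\Ad(w_k) \to \id_M$ in the $u$-topology.

Expand $w_k \xi$ along the orthonormal systems obtained by normalizing $(p_k^\perp \xi_1, p_k \xi_1)$ and $(q_k^\perp \xi_2, q_k \xi_2)$. The matrix of coefficients converges to
$$\frac12 \begin{pmatrix} 1 & 1 \\ 1 & -1 \end{pmatrix},$$
whose singular values are both $1/\sqrt 2$. The distance from $w_k \xi$ to the set of elementary tensors therefore converges to $1/\sqrt 2$.

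By contradiction, assume that $\alpha(M_1)$ is unitarily conjugate to $M_1$ for every $\alpha \in \overline{\Inn(M)}$. An automorphism preserving $M_1$ also preserves $M_2 = M_1' \cap M$. Hence the range of the continuous homomorphism of Polish groups
$$\mathcal U(M) \rtimes (\Aut(M_1) \times \Aut(M_2)) \to \Aut(M) : (u, \beta, \gamma) \mapsto \Ad(u) \circ (\beta \otimes \gamma)$$
contains $\overline{\Inn(M)}$. Applying the open mapping theorem to the preimage of $\overline{\Inn(M)}$, we may write $\Ad(w_k) = \Ad(u_k) \circ (\beta_k \otimes \gamma_k)$ with $u_k \to 1$ strongly. Since $\beta_k \otimes \gamma_k$ is inner, so are $\beta_k$ and $\gamma_k$, as one sees by slicing an implementing unitary. It follows that $u_k^* w_k$ is an elementary tensor, and so is its adjoint $w_k u_k$. But $\|w_k u_k \xi - w_k \xi\| = \|u_k \xi - \xi\| \to 0$. This is a contradiction.
\end{proof}

\section{Examples and applications}

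Let $\sigma : G \curvearrowright B$ be any action of a countable group on a von Neumann algebra, with canonical implementation $(v_g)_g$ on $\rL^2(B)$. The crossed product $M = B \rtimes G$ is in standard form on $\rL^2(B) \otimes \ell^2(G)$, where $b \in B$ acts as $b \otimes 1$ and $u_g = v_g \otimes \lambda_g$. Denote by $\rho$ the right regular representation and by $p_h$ the projection onto $\C \delta_h$. We have
\begin{equation}\label{eq-right}
JbJ = \sum_{h \in G} J_B \sigma_h(b) J_B \otimes p_h \quad \text{and} \quad J u_g J = 1 \otimes \rho_g.
\end{equation}

The space $\cK(M, A)$ is a closed right ideal of $\B(\rL^2(M))$ that is stable under left multiplication by $M$ and by $JMJ$. By the Leibniz rule, it suffices to check the condition $[c, JbJ] \in \cK(M, A)$ for $c$ in a total subset of $\cC$ and for $b$ in a self-adjoint generating subset of $\cA$.

\begin{proof}[Proof of Theorem \ref{thm-examples}]
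$(\rm i)$ We use the boundary algebra of \cite{Oz04}. Put $A = \rL^\infty(X)$ and
$$\mathfrak S = \left\{ f \in \ell^\infty(\Gamma) \mid f - \rho_g f \rho_g^* \in c_0(\Gamma), \; \forall g \in \Gamma \right\}.$$
Since $\Gamma$ is bi-exact, its action by left translations on the spectrum of $\mathfrak S$ is topologically amenable \cite[Section 15.2]{BO08}. So is the diagonal action on the spectrum of $A \otimes_{\min} \mathfrak S$. Let $\cA$ be the ${\rm C^*}$-algebra generated by $A$ and the $u_g$, and let $\cC$ be the ${\rm C^*}$-algebra generated by $\cA$ and $1 \otimes \mathfrak S$. Then $\cC$ is a quotient of the nuclear ${\rm C^*}$-algebra $(A \otimes_{\min} \mathfrak S) \rtimes \Gamma$, and so it is nuclear.

The elements $c = x (1 \otimes f)$, with $x \in \cA$ and $f \in \mathfrak S$, are total in $\cC$. By \eqref{eq-right}, they commute with $JAJ$, and
$$[c, J u_g J] = x (1 \otimes f_0) (1 \otimes \rho_g), \quad \text{where } f_0 = f - \rho_g f \rho_g^* \in c_0(\Gamma).$$
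Since $1 \otimes p_h = u_h e_A u_h^*$ for every $h \in \Gamma$, we have $1 \otimes f_0 \in \cK(M, A)$. Thus $M \in \Cab$.

$(\rm ii)$ As in \cite{HI15}, where $G$ is trivial, we use the Cuntz--Toeplitz algebra. Put $B = \Gamma(H_\R, U)''$. Denote by $H$ the complexification of $H_\R$, by $I$ its canonical conjugation and by $\mathcal F(H)$ its full Fock space, with vacuum vector $\Omega$. Write $\ell(\eta)$ and $r(\eta)$ for the left and right creation operators. By \cite{Sh96}, $B$ is generated by the elements $W(\xi) = \ell(\xi) + \ell(\xi)^*$, where $\xi$ ranges over a real subspace $K_\R \subset H$ determined by $U$. The vector $\Omega$ is cyclic and separating for $B$, and
$$\forall \xi \in K_\R, \quad J_B W(\xi) J_B = r(I \xi) + r(I \xi)^*.$$
The Bogoljubov action comes from an orthogonal representation $\pi : G \curvearrowright H_\R$ that commutes with $U$. It satisfies $\sigma_g(W(\xi)) = W(\pi_g \xi)$, $v_g \Omega = \Omega$ and $v_g \ell(\eta) v_g^* = \ell(\pi_g \eta)$.

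The abelian subalgebra $A = \rL(G)$ lies in the centralizer of the vector state of $\Omega \otimes \delta_e$. It is therefore with expectation, and $e_A = P_\Omega \otimes 1$, where $P_\Omega$ is the projection onto $\C \Omega$. Let $\cA$ be the ${\rm C^*}$-algebra generated by the $W(\xi) \otimes 1$ and the $u_g$. Let $\cC$ be the ${\rm C^*}$-algebra generated by the $\ell(\eta) \otimes 1$, for $\eta \in H$, and the $u_g$. It is a quotient of the crossed product of the nuclear algebra ${\rm C^*}(\ell(H))$ by the amenable group $G$, and so it is nuclear.

By \eqref{eq-right}, $\cC$ commutes with every $J u_g J$. For $\eta, \zeta \in H$, we have
$$[\ell(\eta), r(\zeta) + r(\zeta)^*] = - \langle \eta, \zeta \rangle P_\Omega \quad \text{and} \quad [\ell(\eta)^*, r(\zeta) + r(\zeta)^*] = \langle \zeta, \eta \rangle P_\Omega.$$
Using \eqref{eq-right} again, the commutators of $\ell(\eta) \otimes 1$ and of its adjoint with $J W(\xi) J$ are thus of the form $e_A T$.

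The elements $c = (w \otimes 1) u_g$, where $w$ is a word in the $\ell(\eta)$ and their adjoints, are total in $\cC$. For such an element, $[c, J W(\xi) J]$ is a finite sum of terms $(w' \otimes 1) e_A T$, where $w'$ is an initial subword of $w$. For every $b \in B$, we have
$$\|(w' \otimes 1) e_A - (b \otimes 1) e_A\| = \|w' \Omega - b \Omega\|.$$
Since $B \Omega$ is dense in $\mathcal F(H)$, each of these terms lies in $\cK(M, A)$. Thus $M \in \Cab$.

$(\rm iii)$ This is the case $A = \C 1$ of the definition.
\end{proof}

\begin{proof}[Proof of Application \ref{app-actions}]
Orbit equivalent free actions have isomorphic crossed products, so $(\rm ii)$ implies $(\rm i)$.

Assume $(\rm i)$. By Theorems \ref{thm-upf} and \ref{thm-examples}, we have $m = n$ and, after reordering, $\rL^\infty(X_i) \rtimes \Gamma_i \approx \rL^\infty(Y_i) \rtimes \Lambda_i$ for every $i$. These factors are of type ${\rm III}$, hence isomorphic. By \cite[Theorem A]{HV12}, the crossed product of a free ergodic nonamenable nonsingular action of a hyperbolic group has a unique Cartan subalgebra up to unitary conjugacy. We may therefore choose the isomorphism so that it maps $\rL^\infty(X_i)$ onto $\rL^\infty(Y_i)$. By \cite{FM75}, the two actions are orbit equivalent.
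\end{proof}

\begin{proof}[Proof of Application \ref{app-flows}]
$(\rm i)$ We use the examples of \cite{HV12}. By \cite{Kr75}, there exists an ergodic nonsingular action $\Z \curvearrowright Y$ whose associated flow is $F$. Fix a surjective homomorphism $\kappa : \F_2 \to \Z$, and let $\F_2 \curvearrowright X_0 = [0, 1]^{\F_2}$ be the Bernoulli action. Consider the free action of $\F_2$ on $X_0 \times Y$ given by $g \cdot (x, y) = (gx, \kappa(g) y)$, and put $M(F) = \rL^\infty(X_0 \times Y) \rtimes \F_2$.

The subgroup $\ker \kappa$ acts ergodically on $X_0$. Hence the invariant functions of this action, and those of its Maharam extension, do not depend on the variable in $X_0$. It follows that $M(F)$ is a factor with flow of weights $F$. It is nonamenable, because $\ker \kappa$ is a nonamenable group that preserves the product probability measure, so that $\rL(\ker \kappa) \subset M(F)$ is with expectation. Thus $M(F) \in \Cab$ by Theorem \ref{thm-examples}, and we conclude by Theorem \ref{thm-upf}.

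$(\rm ii)$ By \cite[Application 1]{HT18}, $N(G)$ is a type ${\rm III_0}$ factor with $\rT(N(G)) = G$. It contains a free Araki--Woods factor with expectation and so is nonamenable. Thus $N(G) \in \Cab$ by Theorem \ref{thm-examples}. By Theorem \ref{thm-upf}, the tensor product determines the factors $N(G_i)$ up to isomorphism and permutation, and hence it determines the subgroups $G_i$ up to permutation.
\end{proof}

\end{document}
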